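# Murre's conjectures in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume that homological and numerical equivalence agree over $\overline{\mathbf F}_p$, as Grothendieck's standard conjectures predict. We prove that every smooth projective variety over any field of characteristic $p$ then has a self-dual Chow–Künneth decomposition satisfying the motivic Lefschetz conjecture and Murre's conjectures (B) and (C). The first step of the resulting filtration is the kernel of specialization to a finite field, so conjecture (D) follows from the Tate conjecture for a single reduction. In particular, the standard conjectures imply Beauville's vanishing conjecture and the weak and hard Lefschetz conjectures for Chow groups in characteristic $p$.

## Introduction

Let $X$ be a smooth projective variety of dimension $d$ over a field $K$ of characteristic $p>0$. Fix a prime $\ell\neq p$. We write $H^i(X)$ for $H^i(X_{\overline K},\mathbf Q_\ell)$ and $CH^r(X)$ for the Chow group with rational coefficients. Murre [Mu] proposed the following conjectures.

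(A) The diagonal is a sum of orthogonal idempotents $\pi_0,\dots,\pi_{2d}\in CH^d(X\times X)$ with $\pi_iH^*(X)=H^i(X)$.

(B) $\pi_iCH^r(X)=0$ unless $r\le i\le 2r$.

(C) The filtration $F^\nu CH^r(X)=\ker\pi_{2r}\cap\dots\cap\ker\pi_{2r-\nu+1}$ is independent of the $\pi_i$.

(D) $F^1CH^r(X)=CH^r(X)_{\rm hom}$.

A decomposition as in (A) is a *Chow–Künneth decomposition*. It is *self-dual* if ${}^t\pi_i=\pi_{2d-i}$. It satisfies the *motivic Lefschetz conjecture* if the hard Lefschetz maps are isomorphisms between the corresponding Chow motives. Jannsen [Ja2] showed that Murre's conjectures, taken for all varieties, are equivalent to those of Bloch and Beilinson.

The conjectures have mostly been verified for varieties whose Chow groups can be computed. The following result is our starting point.

**Theorem** (Vial [Vi]). *A smooth complex projective variety with a flat fibration in quadrics over a smooth projective surface has a self-dual Chow–Künneth decomposition satisfying* (B), (D) *and the motivic Lefschetz conjecture.*

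For general varieties, one would like to deduce such statements from the classical conjectures on cycle classes. The difficulty is that those conjectures do not mention rational equivalence. In characteristic $p$, the conditional results of Geisser [Ge] and Kahn [Ka2] assume the Tate conjecture together with Beilinson's conjecture that rational and numerical equivalence agree over finite fields. Following Soulé [So], Kahn proved a criterion which has Kimura's finite-dimensionality [Ki] as its hypothesis on rational equivalence.

**Theorem** (Kahn [Ka1]). *If a smooth projective variety over a finite field has a finite-dimensional motive and satisfies the strong Tate conjecture, then rational and numerical equivalence agree on it.*

Here we make only the following assumption, where $\mathbf F=\overline{\mathbf F}_p$.

(S) *On every smooth projective variety over $\mathbf F$, numerically trivial cycles have trivial $\ell$-adic class.*

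It follows from the standard conjectures of Lefschetz and Hodge type [Kl].

**Theorem** (Theorem 2.1). *Assume* (S). *Every smooth projective variety over a field of characteristic $p$ has a self-dual Chow–Künneth decomposition satisfying* (B), (C) *and the motivic Lefschetz conjecture. Over a finitely generated field, $F^1$ is the kernel of specialization at any closed point of a sufficiently small model.*

Corollary 2.2 deduces Beauville's vanishing conjecture and the Lefschetz conjectures for Chow groups. The theorem is conditional on (S), and it falls short of Murre's conjectures in two ways. We obtain (D) only when one reduction of $X$ satisfies the Tate conjecture, and we obtain nothing in characteristic zero.

In Section 1 we prove a relation, modulo rational equivalence, between permutations on a power of an affine variety. It comes from degenerating the determinant of a family of cyclic covers. In Section 2 we combine it with Frobenius, first over finite fields and then on the total space of a family.

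Several ingredients are borrowed. Lemma 1.2 is an instance of Voisin's spreading method [Vo]. Lemma 1.3 and Step 3 of §2.2 follow André's deformation principle [An]. Degeneration as a route to finiteness of motives is due to Ayoub [Ay]. Our use of Deligne's greatest common divisor theorem follows Katz and Messing [KM]. Proposition 2.5 uses a minimal weight filtration in the sense of Wildeshaus [Wi], and Step 6 is Jannsen's argument [Ja2].

**Notations.** $DM(T)$ is the category of constructible rational motives over $T$, with its six operations and $\ell$-adic realization [CD]. For a variety $f:T\to\operatorname{Spec}k$ we put $h(T)=f_*\mathbf 1$ and $h_c(T)=f_!\mathbf 1$. We write $M\langle r\rangle=M(r)[2r]$, so that $CH^r(T)=\operatorname{Hom}(\mathbf 1,h(T)\langle r\rangle)$ for smooth $T$. Chow motives are contravariant. Over a perfect field they are the objects of weight zero in $DM$ [Bo]. Cohomology is always geometric.

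Under (S), homological motives over $\mathbf F$ or a finite field form a semisimple abelian category [Ja1]. Suppose that $M$ is a Chow motive over such a field whose homologically trivial endomorphisms are nilpotent. This holds if $M_{\mathbf F}$ is finite-dimensional [Ki, 7.5]. We then have the following lifting property.

(L) Homological direct sum decompositions of $M$ lift. A morphism of Chow motives $M\to M'$ that is injective on cohomology has a retraction. A morphism $M'\to M$ that is surjective on cohomology has a section.

We also use this consequence of [dJ] and [De].

(W) Let $T$ be smooth and quasi-projective over $\mathbf F$ or a finite field. Then $h(T)$ is a direct summand of $h(T')$, where $T'$ is the complement of a strict normal crossing divisor in a smooth projective variety $\overline T$. The image of $H^i(\overline T)\to H^i(T')$ is the part of weight $i$. Its kernel is the sum of the Gysin images of the boundary components.

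## 1. A relation between permutations on powers of an affine variety

In this section we assume (S) and extend coefficients to $\overline{\mathbf Q}\subset\overline{\mathbf Q}_\ell$. Let $X$ be a connected smooth projective variety of dimension $d\ge1$ over $\mathbf F$. Let $Y=\{a=0\}$ be a smooth hyperplane section, and put $L=\mathcal O(Y)$ and $U=X\smallsetminus Y$. We study the cycle
$$\alpha_N=\sum_{\sigma\in\mathfrak S_N}\operatorname{sgn}(\sigma)^{d+1}[\Gamma_\sigma],$$
where $\Gamma_\sigma$ is the graph of the permutation $\sigma$ of $N$ factors.

Choose a general $a_1\in H^0(X,L)$. Let $\Omega$ be an algebraic closure of $\mathbf F(t)$ and put $a_0=a+ta_1$. The divisor $A=\{a_0=0\}\subset X_\Omega$ is smooth and transverse to $Y$. Writing $\chi$ for the Euler characteristic, set
$$X^\circ=X_\Omega\smallsetminus(A\cup Y),\qquad b_0=|\chi(X^\circ)|,\qquad N=b_0+1.$$

For an integer $D$, let $P$ be the affine space $H^0(X,L^D)$. Let $P^\circ\subset P$ consist of the sections $g$ whose divisor is smooth and transverse to $Y$. The number $b=|\chi(U\smallsetminus\{g=0\})|$ is constant on $P^\circ$ and tends to infinity with $D$. Fix $D\ge 2N$, prime to $p$, such that $b\ge N$. Then fix a prime $m>\max(b,D,p)$ and a nontrivial character $\psi$ of $\mu_m$.

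For a unit $\varphi$ on a variety $T$, let $\mathcal K(\varphi)\in DM(T)$ be the $\psi$-part of the direct image of $\mathbf 1$ from the cover $z^m=\varphi$. It is invertible and multiplicative in $\varphi$. Let $CH(T,\varphi)$ be the $\psi$-part of the Chow group of this cover. For smooth $T$ we have $CH^r(T,\varphi)=\operatorname{Hom}(\mathbf 1,\mathcal K(\varphi)\langle r\rangle)$.

**Lemma 1.1.** *Let $\mathbf G_m$ act on $T$, and let $j:T^\circ\to T$ be an invariant open subset. Let $\varphi$ be a unit on $T^\circ$ of weight $e$, with $m\nmid e$. Then $j_*\mathcal K(\varphi)$ vanishes on the fixed locus.*

*Proof.* By smooth base change, the pullback of $j_*\mathcal K(\varphi)$ along the action map is $\mathcal K(s^e)\boxtimes j_*\mathcal K(\varphi)$, where $s$ is the coordinate of $\mathbf G_m$. Its restriction $\mathcal F$ to the fixed locus therefore satisfies $\mathbf 1\boxtimes\mathcal F\simeq\mathcal K(s^e)\boxtimes\mathcal F$. Push forward with compact supports along $\mathbf G_m$. The right side becomes zero, while the left side contains $\mathcal F[-1]$ as a summand. ∎

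Put $\mathcal U=\{(g,x)\in P\times U:g(x)\ne0\}$, with projection $q$ to $P$ and unit $\varphi=g/a^D$. On $P^\circ$ define
$$V=q_!\mathcal K(\varphi)[d].$$
Write $q_n:\mathcal U^n\to P$ for the $n$-th fibre power and $\mathcal K_n=\mathcal K(\prod_j\varphi(x_j))$.

Along the two boundary divisors in $P^\circ\times X$, the function $\varphi$ has orders $1$ and $-D$. Lemma 1.1, applied in étale local coordinates, shows that the $!$-extension and the $*$-extension of $\mathcal K_n$ to $P^\circ\times X^n$ agree. Hence
$$V^{\otimes n}=q_{n!}\mathcal K_n[nd]=q_{n*}\mathcal K_n[nd].\tag{1}$$
The same argument applies after base change, and with $\varphi^{-1}$ in place of $\varphi$. In particular $V^\vee=q_!\mathcal K(\varphi^{-1})(d)[d]$.

We shrink $P^\circ$ freely, so we may assume that $V$ is dualizable. By (1) and Artin vanishing, its realization $V_\ell$ is a lisse sheaf in degree zero. It has rank $b$, because a tame rank one twist does not change the Euler characteristic [Il].

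**Lemma 1.2.** *At the generic point of $P$, every endomorphism of $V^{\otimes N}$ is a linear combination of permutations.*

*Proof.* Put $\Phi=\prod_{j=1}^N\varphi(y_j)/\varphi(x_j)$ on $\mathcal U^{2N}$. Base change and duality give
$$\operatorname{Hom}(q_{N!}\mathcal K_N,q_{N*}\mathcal K_N)=CH^{Nd}(\mathcal U^{2N},\Phi).\tag{2}$$
The permutations correspond to the graphs $\Gamma_\sigma$, on which $\Phi=1$. By (1), the group (2) surjects onto the endomorphisms at the generic point. Each $\Gamma_\sigma$ is irreducible of codimension $Nd$. By localization, it suffices to show that $CH(-,\Phi)$ vanishes on each stratum of some stratification of the complement of the graphs.

Stratify $U^{2N}$ according to which coordinates coincide. On a stratum $\Sigma$, let $u_1,\dots,u_k$ be the distinct points. Let $n_i$ be the multiplicity of $u_i$ among the $y_j$ minus its multiplicity among the $x_j$. Away from the graphs some $n_i$ is nonzero, say $n_1$, and $|n_1|\le N<m$.

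Since $k\le 2N\le D$, evaluation of $P$ at these points is surjective. The functions $t_i=\varphi(u_i)$ thus make the part of $\mathcal U^{2N}$ over $\Sigma$ an affine space bundle over $\mathbf G_m^k\times\Sigma$, with $\Phi=\prod t_i^{n_i}$. The group $\mathbf G_m$ acts on the cover $z^m=\prod t_i^{n_i}$ of this base by $(t_1,z)\mapsto(s^mt_1,s^{n_1}z)$. This action contains all deck transformations, and it is trivial on Chow groups. So the $\psi$-part is zero. ∎

The sheaf $\det V_\ell$ descends to a finite field, so its geometric monodromy is finite [De, 1.3.4]. Let $\delta$ be the corresponding rank one Artin motive on $P^\circ$. The next lemma is the only use of (S) in this section.

**Lemma 1.3.** *There is an endomorphism of $\Lambda^bV$ of trace $1$ that factors through $C\otimes\delta$ for some $C\in DM(\mathbf F)$.*

*Proof.* The motive $W=\Lambda^bV\otimes\delta^{-1}$ has constant realization of rank one. By (1), $W[-bd]$ is a summand of both $f_!\mathbf 1$ and $f_*\mathbf 1$, where $f:T\to P^\circ$ and $T$ is a finite étale cover of $\mathcal U^b|_{P^\circ}$. Likewise, for $x\in P^\circ(\mathbf F)$, the motive $W_x[-bd]$ is a summand of both $h_c(T_x)$ and $h(T_x)$. It therefore has weight zero, and is a Chow motive.

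The line $H^0(P^\circ,W_\ell)\simeq H^0(W_x)$ is thus a summand of $H^{bd}(T)$ of weight $bd$. Put $C=h(\overline T)[bd]$. By (W) and adjunction, there is a morphism $\omega:C\to W$ on $P^\circ$ that is surjective on realizations. The same argument for $W^\vee$ gives $\omega':W\to C'$, injective on realizations, with $C'[-bd]$ a Chow motive over $\mathbf F$.

By semisimplicity, $\omega_x$ has a homological section $s:W_x\to C$, and $\omega'_x$ has a homological retraction $s':C'\to W_x$. The endomorphism $\omega ss'\omega'$ of $W$ acts as the identity on $W_\ell$. Tensor it with $\delta$. ∎

**Proposition 1.4.** *After shrinking $P^\circ$, the antisymmetrizer of $V^{\otimes N}$ factors through*
$$\mathcal G=C\otimes\delta\otimes(V^\vee)^{\otimes(b-N)}.$$

*Proof.* View the endomorphism of Lemma 1.3 as an endomorphism of $V^{\otimes b}$. Let $f$ be its partial trace over the last $b-N$ factors. Then $f$ factors through $\mathcal G$, and $\sigma f=\operatorname{sgn}(\sigma)f$ for all $\sigma\in\mathfrak S_N$. By Lemma 1.2, $f$ is generically a scalar multiple of the antisymmetrizer. The scalar is nonzero because $f$ has trace $1$. ∎

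Now extend the ground field to $\Omega$. For a general $g_1\in P(\Omega)$, consider the curve
$$g_\varepsilon=a_0^D+\varepsilon^Dg_1.$$
Let $S$ be a small Zariski neighbourhood of $0$ in the $\varepsilon$-line such that $S^\circ=S\smallsetminus\{0\}$ maps to $P^\circ$. Write $j:S^\circ\to S$ and $i:\{0\}\to S$ for the inclusions, and pull $\mathcal G$ back to $S^\circ$.

**Proposition 1.5.** *We have $i^*j_*\mathcal G=0$.*

*Proof.* Let $\mathcal X$ be the blow-up of $X\times S$ along $A\times\{0\}$. Its special fibre is the reduced divisor $X\cup E$, where $E$ is exceptional. In the two charts we have
$$a_0=\varepsilon u,\quad g_\varepsilon=\varepsilon^D(u^D+g_1);\qquad\qquad \varepsilon=a_0v,\quad g_\varepsilon=a_0^D(1+v^Dg_1).$$
Since $p\nmid D$ and $g_1$ is general, the special fibre and the strict transforms of $Y\times S$ and $\{g_\varepsilon=0\}$ form a strict normal crossing divisor. The function $\varphi$ has order $0$ along $X$ and order $D$ along $E$.

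We first compute the ramification of $\delta$. The $\ell$-adic nearby cycles of the extension by zero of $\mathcal K(\varphi)$ are given by the usual tame calculation [SGA7, I.3.3 and XIII.2.1.11]. They vanish along the horizontal divisors. They also vanish along $X\cap E$, where the character on the vanishing torus is nontrivial because $m\nmid D$.

On the two remaining open strata, $X^\circ$ and $E^\circ$, they are tame of rank one. Inertia acts trivially on the first, and through the character of $\mathcal K(\varepsilon^D)$ on the second. These characters therefore occur in $V_\ell$ with multiplicities $b_0$ and $b'=b-b_0$. Hence $\delta$ is the product of $\mathcal K(\varepsilon^{Db'})$ and an Artin motive unramified at $0$.

Put $n=b-N=b'-1$. Up to a tensor factor that extends to a dualizable object on $S$, formula (1) identifies $\mathcal G$ with the direct image from $\mathcal U^n_{S^\circ}$ of $\mathcal K(\Theta)$, where
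$$\Theta=\varepsilon^{Db'}\prod_{k=1}^n\varphi(x_k)^{-1}.$$
Let $J:\mathcal U^n_{S^\circ}\to\mathcal X^n_S$ be the inclusion in the fibre power. By proper base change, it suffices to show that $J_*\mathcal K(\Theta)$ vanishes on the special fibre.

This is an étale local question. On each factor choose coordinates for the normal crossing divisor in which $\varepsilon$ is the product of the one or two vertical coordinates. Then $\varphi$ is a monomial, up to a unit that we may assume is an $m$-th power.

Choose one vertical coordinate on each factor. Let $\mathbf G_m$ act with weight one on the chosen coordinates and on $\varepsilon$, and trivially on the other coordinates. This defines an action on the local model of $\mathcal X^n_S$. As the choices vary, the fixed loci cover the special fibre. If the coordinate defining $E$ was chosen on $c$ factors, then $\Theta$ has weight $D(b'-c)$. As $0\le c\le b'-1$ and $b'<m$, this weight is prime to $m$. Lemma 1.1 concludes the proof. ∎

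**Theorem 1.6.** *Assume* (S). *Then $\alpha_N=0$ in $CH^{Nd}(U^N\times U^N)$.*

*Proof.* The family $\mathcal U_S\to S$ is smooth, with special fibre $X^\circ$. For this family put $\mathcal A=q_{N!}\mathcal K_N$ and $\mathcal B=q_{N*}\mathcal K_N$. As in (2), $\alpha_N$ defines a morphism $\mathcal A\to\mathcal B$. Over $S^\circ$ it is a shift of the antisymmetrizer of $V^{\otimes N}$, since the shift in the definition of $V$ contributes the sign $\operatorname{sgn}^d$. Consider the composite
$$\mathcal A\xrightarrow{\alpha_N}j_*j^*\mathcal B\xrightarrow{\{\varepsilon\}}j_*j^*\mathcal B(1)[1]\xrightarrow{\partial}i_*i^!\mathcal B(1)[2].$$
By Propositions 1.4 and 1.5, the first arrow factors through a shift of $j_*\mathcal G=j_!\mathcal G$. So the composite is zero.

By purity and the residue formula $\partial(\{\varepsilon\}\cdot\alpha)=\pm\alpha|_{\varepsilon=0}$, the composite is, up to sign, the restriction of $\alpha_N$ to the special fibre. Thus $\alpha_N=0$ in $CH^{Nd}((X^\circ)^{2N},\Phi)$, where now $\varphi=(1+ta_1/a)^D$.

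This relation descends from $\Omega$ to $\mathbf F(t)$. The family $\{1+ta_1/a\ne0\}\subset U\times\mathbf A^1$ is smooth over the $t$-line. Its fibre at $t=0$ is $U$, and there $\varphi=1$. Specializing on the cover defined by $\Phi$ [Fu, §20.3] gives the theorem. ∎

We return to rational coefficients.

**Corollary 1.7.** *Suppose that $\iota:Y\hookrightarrow X$ is defined over a finite field $k$. Let $u:M\to h(X)$ and $v:h(X)\to M$ be morphisms of Chow motives over $k$ with $\iota^*u=0$ and $v\iota_*=0$. Then $vu$ is algebraic over $\mathbf Q$. If $vu$ is invertible, then $M$ is finite-dimensional.*

*Proof.* Theorem 1.6 descends to $k$. So on $X^N\times X^N$, the cycle $\alpha_N$ is a sum of cycles each having one coordinate in $Y$. Each of these correspondences either begins with $\iota^*$ on one factor or ends with $\iota_*$ on one factor. Hence
$$\alpha_N\circ(vu)^{\otimes N}=v^{\otimes N}\alpha_Nu^{\otimes N}=0.$$
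The partial trace over $N-1$ factors is a rational polynomial in $vu$ with leading term $\pm(N-1)!\,(vu)^N$. This proves the first claim. If $vu$ is invertible, we get $\Lambda^NM=0$ for $d$ even and $\operatorname{Sym}^NM=0$ for $d$ odd. ∎

## 2. Murre's conjectures over fields of characteristic $p$

When $K$ is finitely generated, a *model* of $X$ is a smooth projective morphism $f:\mathcal X\to B$ with generic fibre $X$, where $B$ is smooth, affine and geometrically connected over a finite field $k$.

**Theorem 2.1.** *Assume* (S). *Let $X$ be smooth and projective of dimension $d$ over a field $K$ of characteristic $p$.*

1. *Homologically trivial endomorphisms of $h(X)$ are nilpotent, and $X$ satisfies the Lefschetz standard conjecture.*
2. *$X$ has a self-dual Chow–Künneth decomposition. Every Chow–Künneth decomposition satisfies the motivic Lefschetz conjecture, for every polarization.*
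3. *Every Chow–Künneth decomposition satisfies* (B). *Moreover $\pi_iCH^r(X)=0$ if $2r-i>\operatorname{trdeg}(K/\mathbf F_p)$.*
4. *Conjecture* (C) *holds. The filtration is multiplicative and is preserved by correspondences.*
5. *Suppose that $K$ is finitely generated, and that a Chow–Künneth decomposition extends to relative orthogonal idempotents summing to the diagonal on a model $\mathcal X\to B$. For every closed point $x\in B$, restriction to the fibre induces a map $CH^r(X)\to CH^r(\mathcal X_x)$ whose kernel is $F^1CH^r(X)$.*

The condition in (5) holds after shrinking $B$.

**Corollary 2.2.** *Assume* (S). *The following hold in characteristic $p$.*

(a) *For an abelian variety $A$, Beauville's eigenspaces $CH^r_{(s)}(A)$ vanish for $s<0$.*

(b) *For an ample class $L$ and $2r\le d$, the map $L^{d-2r}:CH^r(X)\to CH^{d-r}(X)$ is injective.*

(c) *For a smooth hyperplane section $Y$, the map $CH^r(X)\to CH^r(Y)$ is bijective if $2r<\dim Y$ and injective if $2r=\dim Y$.*

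(d) *In the situation of* (5), *if one fibre $\mathcal X_x$ satisfies the Tate conjecture in codimension $r$, then* (D) *holds for $CH^r(X)$.*

*Proof.* For the Chow–Künneth decomposition of [DM] we have $CH^r_{(s)}(A)=\pi_{2r-s}CH^r(A)$. This gives (a).

Write $h^i(X)=(X,\pi_i)$. The maps in (b) and (c) preserve the finite filtration $F$. On graded pieces they are induced by morphisms with source $h^i(X)$, where $i\le 2r$. By the Lefschetz standard conjecture, these morphisms have homological left inverses, which are two-sided in (c) when $i<\dim Y$. By nilpotence the same holds modulo rational equivalence.

For (d), Frobenius is central in a semisimple algebra of homological correspondences, so it acts semisimply. By nilpotence, its generalized eigenspace for the eigenvalue $1$ on $h(\mathcal X_x)\langle r\rangle$ is a summand. This summand carries all of $CH^r(\mathcal X_x)$. By the Tate conjecture and (L), it is a sum of copies of $\mathbf 1$, as in [Ka1]. Hence $CH^r(\mathcal X_x)_{\rm hom}=0$, and (5) gives $CH^r(X)_{\rm hom}\subset F^1$. The opposite inclusion follows from the definition of $F^1$. ∎

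We begin with varieties over finite fields.

### 2.1. The case of finite fields

Every Chow motive over $k=\mathbf F_q$ has a Frobenius endomorphism $\mathrm{Fr}$, which commutes with all morphisms [So]. Let $X$ be geometrically connected of dimension $d\ge2$ over $k$, and let $\iota:Y\hookrightarrow X$ be a smooth hyperplane section. The hard Lefschetz theorem [De] gives
$$H^*(Y)=\iota^*H^*(X)\oplus H^{d-1}_{\rm van}(Y),\qquad H^{d-1}_{\rm van}(Y)=\ker\iota_*.$$

**Lemma 2.3.** *Assume* (S) *and that $h(Y_{\mathbf F})$ is finite-dimensional. The decomposition above lifts to $h(Y)=I\oplus V_Y$. There is a decomposition $h(X)\simeq I\oplus J\oplus M$, with $J$ a summand of $I\langle-1\rangle$, such that the composites*
$$M\to h(X)\xrightarrow{\iota^*}h(Y)\to I\qquad\text{and}\qquad I\langle-1\rangle\xrightarrow{\iota_*}h(X)\to M$$
*are zero.*

*Proof.* The first assertion follows from (L). Write $\rho:h(X)\to I$ and $\gamma:I\langle-1\rangle\to h(X)$ for the two maps, and put $\theta=\rho\gamma$. On cohomology, $\rho$ is surjective and $\gamma$ is injective.

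Decompose $I\langle-1\rangle=J_0\oplus J$ so that $H^*(J)$ is the kernel of $\theta$ on cohomology. By (L), $\theta$ identifies $J_0$ with a summand of $I$, and $\rho$ has a section. We may therefore choose a section $s$ of $\rho$ with $s\theta=\gamma$ on $J_0$.

The morphism $(1-s\rho)\gamma:I\langle-1\rangle\to\ker\rho$ vanishes on $J_0$. On $J$ it is injective on cohomology, so it is split injective. Take for $M$ a complement of its image in $\ker\rho$. ∎

We need Deligne's greatest common divisor theorem [De, 4.5.1]. Consider a sufficiently general Lefschetz pencil of hypersurface sections of large degree, which exists after a finite extension of $k$. The theorem says that a polynomial $\prod(1-\beta_iT)$ divides $\det(1-\mathrm{Fr}\,T\mid H^{d-1}(X))$ provided that $\prod(1-\beta_i^nT)$ divides the corresponding polynomial of every smooth member over every $\mathbf F_{q^n}$. Apply this to $(1-\beta T)\det(1-\mathrm{Fr}\,T\mid H^{d-1}(X))$. We obtain:

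(G) For each $\beta\in\overline{\mathbf Q}_\ell^\times$, there is a smooth member $Y$ over some $\mathbf F_{q^n}$ such that $\beta^n$ is not an eigenvalue of Frobenius on $H^{d-1}_{\rm van}(Y)$.

**Proposition 2.4.** *Assume* (S). *Then every Chow motive over $\mathbf F$ is finite-dimensional.*

*Proof.* We show by induction on $d$ that $h(X_{\mathbf F})$ is finite-dimensional. The case $d\le1$ is in [Ki]. We may enlarge $k$ at will.

Choose any smooth hyperplane section $Y$. By induction and nilpotence, some nonzero $Q\in\mathbf Q[T]$ annihilates Frobenius on $h(Y)\oplus h(Y)\langle-1\rangle$. Corollary 1.7 applies to $u=v=Q(\mathrm{Fr})$, so Frobenius on $h(X)$ is algebraic over $\mathbf Q$. Hence $h(X)$ is a finite sum of primary parts $h(X)_R$, indexed by irreducible polynomials $R$.

Fix $R$ and a root $\beta$. We now choose a new $Y$, over some $\mathbf F_{q^n}$, such that $\beta^n$ is not an eigenvalue on $V_Y\oplus V_Y\langle-1\rangle$. These two motives have weights $d-1$ and $d+1$, so at most one of them imposes a condition, and (G) provides such a $Y$.

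Work over $\mathbf F_{q^n}$, and let $R'$ be the minimal polynomial of $\beta^n$. The characteristic polynomial on $V_Y$ is rational. So some polynomial $Q'$ prime to $R'$ annihilates Frobenius on $V_Y\oplus V_Y\langle-1\rangle$.

Take $M$ as in Lemma 2.3. Let $u$ and $v$ be the inclusion and the projection of $M_{R'}$, each composed with $Q'(\mathrm{Fr})$. Then $\iota^*u=0$ and $v\iota_*=0$, while $vu=Q'(\mathrm{Fr})^2$ is invertible. By Corollary 1.7, $M_{R'}$ is finite-dimensional. Finally $h(X)_R$ becomes a summand of $I\oplus J\oplus M_{R'}$, which is finite-dimensional over $\mathbf F$. ∎

Thus (L) holds for every Chow motive $C$ over a finite field. By nilpotence, the weights of Frobenius give a decomposition $C=\bigoplus C^i$, where $C^i$ has cohomology only in degree $i$. All morphisms respect this decomposition.

### 2.2. Proof of Theorem 2.1

Step 1 extends the result over finite fields to open varieties. We then apply it to the total space of a model, where the Leray spectral sequence controls the action of relative correspondences. Steps 2 to 4 construct the projectors. Steps 5 to 7 determine their action on Chow groups.

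Rational Chow groups inject under field extensions, and any finite set of cycles and relations is defined over a finitely generated field. We may therefore assume that $K$ is finitely generated. We choose a model $f:\mathcal X\to B$ and shrink it as needed.

*Step 1. Open varieties over a finite field.*

**Proposition 2.5.** *Assume* (S). *Let $T$ be smooth and quasi-projective over a finite field, and let $\gamma$ be an endomorphism of $h(T)$.*

(i) *If $\gamma$ is nilpotent on $H^{2r}(T)$, then it is nilpotent on $CH^r(T)$.*

(ii) *Suppose that $\gamma$ is idempotent. Let $\rho:h(T)\to M$ be a morphism to a Chow motive. If $\rho$ is injective on $\gamma H^{2r}(T)$, then it is injective on $\gamma CH^r(T)$.*

*Proof.* Using (W) and extending $\gamma$ and $\rho$ by zero, we may assume $T=T'$. By (L), we can write $h(\overline T)=C\oplus C'$, where the inclusion of $C'$ factors through the Gysin map from the boundary components and $H^*(C')$ is the image of that map.

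The restriction $C'\to h(T)$ is zero. By (W), the restriction $c:C\to h(T)$ is injective on cohomology. Since cycles extend from open subsets, every morphism from a Chow motive to $h(T)$ factors through $h(\overline T)$, and hence through $c$.

This has two consequences. First, there is an endomorphism $\gamma_C$ of $C$ with $c\gamma_C=\gamma c$. Second, the map
$$\operatorname{Hom}(\mathbf 1,C^{2r}\langle r\rangle)=\operatorname{Hom}(\mathbf 1,C\langle r\rangle)\longrightarrow CH^r(T)$$
is surjective.

In case (i), $\gamma_C$ is nilpotent on $H^*(C^{2r})\subset H^{2r}(T)$. It is therefore nilpotent on $C^{2r}$, and so $\gamma$ is nilpotent on $CH^r(T)$.

In case (ii), $\gamma_C^2-\gamma_C$ is nilpotent. Hence $Q(\gamma_C)$ is idempotent for some polynomial $Q$ with $Q(0)=0$ and $Q(1)=1$, and it still lifts $\gamma$. Let $C''$ be its image in $C^{2r}$. Then $\operatorname{Hom}(\mathbf 1,C''\langle r\rangle)$ surjects onto $\gamma CH^r(T)$. The morphism $\rho c:C''\to M$ is injective on cohomology, so it has a retraction by (L). The claim follows. ∎

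*Step 2. Nilpotence.* Let $\gamma\in CH^d(X\times X)$ be homologically trivial, and extend it to $T=\mathcal X\times_B\mathcal X$. The relative correspondence $\mathrm{id}\times\gamma$ acts as zero on the cohomology sheaves of $T\to B$. By the Leray spectral sequence it is nilpotent on $H^*(T)$. By Proposition 2.5(i) it is nilpotent on $CH^d(T)$. Its $n$-th power sends the diagonal to $\gamma^n$, so $\gamma$ is nilpotent.

*Step 3. The Lefschetz standard conjecture.* Let $L$ be a relatively ample class, and let $\Lambda$ be the lowering operator of the associated $\mathfrak{sl}_2$-triple. With $T$ as in Step 2, $\Lambda$ is a global section of the $2d$-th cohomology sheaf of $T\to B$. At a point $x\in B(\mathbf F)$ it is algebraic, since the Lefschetz decomposition can be carried out in the semisimple category of homological motives.

The Leray spectral sequence degenerates by the hard Lefschetz theorem. Together with (W), this shows that $\Lambda_x$ lies in the cohomological image of $h(\overline T)\to h(T_x)$. By semisimplicity, it is the image of an algebraic class.

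The resulting cycle on $T_{\mathbf F}$ has class $\Lambda$ on one fibre, hence on all fibres. Averaging over a finite extension of $k$ gives a cycle on $X\times X$ with class $\Lambda$. This completes the proof of (1).

*Step 4. The projectors.* By (1), the Künneth projectors are algebraic and lift to a Chow–Künneth decomposition $(\pi_i)$. Put $\pi_i'={}^t\pi_{2d-i}$ and $u=\sum_i\pi_i'\pi_i$. Then ${}^tu=u$ and $u\pi_i=\pi_i'u$, and $u-1$ is nilpotent. The binomial series defines a symmetric square root $s$ of $u$. The idempotents $s\pi_is^{-1}$ are self-dual, because
$${}^t(s\pi_is^{-1})=s^{-1}\pi'_{2d-i}s=s\pi_{2d-i}s^{-1}.$$

For any Chow–Künneth decomposition and any $i\le d$, the morphism
$$\pi_{2d-i}L^{d-i}\pi_i:h^i(X)\to h^{2d-i}(X)\langle d-i\rangle$$
has a homological inverse by Step 3. By Step 2 it is an isomorphism. This proves (2).

*Step 5. Conjecture* (B). Let $\pi\in CH^d(X\times X)$ be any idempotent with $\pi H^*(X)\subset H^i(X)$. Extend it to a relative idempotent. The Leray spectral sequence gives
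$$\pi H^{2r}(\mathcal X)=H^{2r-i}(B,\pi R^if_*\mathbf Q_\ell).\tag{3}$$
This group is zero if $i>2r$. Since $B$ is affine, it is also zero if $2r-i>\dim B$. In either case, Proposition 2.5(i) gives $\pi CH^r(\mathcal X)=0$, and hence $\pi CH^r(X)=0$.

It remains to treat $\pi_i$ for $i<r\le d$. After extending $K$, choose a smooth linear section $Z\subset X$ of dimension $i$. The isomorphism of Step 4 factors through $h(Z)$, so $h^i(X)$ is a summand of $h(Z)$. As $CH^r(Z)=0$, we get $\pi_iCH^r(X)=0$. This proves part (3).

*Step 6. Conjecture* (C). By Step 5,
$$F^\nu CH^r(X)=\bigoplus_{i\le2r-\nu}\pi_iCH^r(X).$$
Let $X'$ have a Chow–Künneth decomposition $(\pi'_j)$, and let $\gamma\in CH^{d+e}(X\times X')$. The cycle $\pi'_j\gamma\pi_i$ is the image of $\gamma$ under ${}^t\pi_i\times\pi'_j$, an idempotent with cohomology in degree $2d-i+j$. By Step 5 this cycle vanishes when $j>i+2e$. So $\gamma$ preserves $F^\nu$.

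Taking $X'=X$ and $\gamma=\Delta_X$, with two different decompositions, proves (C). The product decomposition on $X\times X$, followed by pullback to the diagonal, gives $F^\nu\cdot F^\mu\subset F^{\nu+\mu}$. This proves (4).

*Step 7. Specialization.* Take a model and a closed point $x$ as in (5). By Step 5 over the finite residue field, restriction to $\mathcal X_x$ annihilates $\pi_iCH^r(\mathcal X)$ for $i\ne2r$.

By formula (3), $\pi_{2r}H^{2r}(\mathcal X)=H^0(B,R^{2r}f_*\mathbf Q_\ell)$, and this group injects into $H^{2r}(\mathcal X_x)$. Proposition 2.5(ii) then shows that
$$\pi_{2r}CH^r(\mathcal X)\longrightarrow CH^r(\mathcal X_x)$$
is injective, for every closed point $x$.

A class that vanishes on the generic fibre vanishes on some closed fibre. So the surjection $\pi_{2r}CH^r(\mathcal X)\to\pi_{2r}CH^r(X)$ is bijective. Restriction to $\mathcal X_x$ therefore factors through $CH^r(X)$, with kernel $\ker\pi_{2r}=F^1CH^r(X)$. This proves (5) and completes the proof of Theorem 2.1. ∎

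**Remark.** The recent preprint [OA] obtains the Tate conjecture for all abelian varieties over finite fields. Granting it, Corollary 2.2(d) shows that (S) implies all four of Murre's conjectures for abelian varieties over any field of characteristic $p$. Nothing else here depends on that preprint.

## References

[An] Y. André, *Pour une théorie inconditionnelle des motifs*, Publ. Math. IHÉS 83 (1996).

[Ay] J. Ayoub, *The motivic vanishing cycles and the conservation conjecture*, in Algebraic cycles and motives I, LMS Lecture Notes 343 (2007).

[Bo] M. Bondarko, *Weights for relative motives: relation with mixed complexes of sheaves*, IMRN (2014).

[CD] D.-C. Cisinski and F. Déglise, *Triangulated categories of mixed motives*, Springer (2019); *Étale motives*, Compositio Math. 152 (2016).

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

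[DM] C. Deninger and J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform*, J. reine angew. Math. 422 (1991).

[Fu] W. Fulton, *Intersection theory*, 2nd ed., Springer (1998).

[Ge] T. Geisser, *Tate's conjecture, algebraic cycles and rational K-theory in characteristic p*, K-Theory 13 (1998).

[Il] L. Illusie, *Théorie de Brauer et caractéristique d'Euler–Poincaré*, Astérisque 82–83 (1981).

[Ja1] U. Jannsen, *Motives, numerical equivalence, and semi-simplicity*, Invent. Math. 107 (1992).

[Ja2] U. Jannsen, *Motivic sheaves and filtrations on Chow groups*, Proc. Sympos. Pure Math. 55.1 (1994).

[Ka1] B. Kahn, *Équivalences rationnelle et numérique sur certaines variétés de type abélien sur un corps fini*, Ann. Sci. ÉNS 36 (2003).

[Ka2] B. Kahn, *Algebraic K-theory, algebraic cycles and arithmetic geometry*, in Handbook of K-theory, Springer (2005).

[Ki] S.-I. Kimura, *Chow groups are finite dimensional, in some sense*, Math. Ann. 331 (2005).

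[Kl] S. Kleiman, *Algebraic cycles and the Weil conjectures*, in Dix exposés sur la cohomologie des schémas (1968).

[KM] N. Katz and W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

[Mu] J. Murre, *On a conjectural filtration on the Chow groups of an algebraic variety I*, Indag. Math. 4 (1993).

[OA] OpenAI, *The rational Hodge conjecture for CM abelian varieties*, preprint (2026), github.com/openai/math.

[SGA7] *Groupes de monodromie en géométrie algébrique*, Lecture Notes in Math. 288 and 340.

[So] C. Soulé, *Groupes de Chow et K-théorie de variétés sur un corps fini*, Math. Ann. 268 (1984).

[Vi] C. Vial, *Chow groups of smooth varieties fibred by quadrics*, arXiv preprint (2012).

[Vo] C. Voisin, *The generalized Hodge and Bloch conjectures are equivalent for general complete intersections*, Ann. Sci. ÉNS 46 (2013).

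[Wi] J. Wildeshaus, *Weights and conservativity*, Algebr. Geom. 5 (2018).
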